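\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=28mm]{geometry}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\T}{\mathbb T}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cK}{\mathcal K}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\fc}{\mathfrak c}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ad}{ad}
\title[Full-dimensional tori of arbitrary size]{Full-dimensional invariant tori of arbitrary size for the perturbed modified KdV equation}
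\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We study the equation $u_t=-u_{xxx}+6u^2u_x+\partial_x(u^5)$ on the circle.
For every infinite set of tangential sites, including the set of all sites,
and for almost every value of the $L^2$ norm, however large, we construct
invariant tori filled with almost periodic solutions. The amplitudes may
decay polynomially.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

Wu and Yuan~\cite{WY} recently found small infinite-dimensional invariant tori,
on sparse sets of Fourier modes, for a quintic perturbation of the mKdV equation.
We show that neither smallness nor sparsity is needed. We consider
\begin{equation}\label{pde}
 u_t=-u_{xxx}+\partial_xf(u),\qquad x\in\T=\R/2\pi\Z,\qquad \av u=0,
\end{equation}
where $u$ is real and $\av u$ is its mean. Throughout, $f$ is an odd entire
function with nonnegative Taylor coefficients and $f(u)=2u^3+O(u^5)$.
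The equation of~\cite{WY} is the case $f(u)=2u^3+u^5$. The flow conserves the
mass $M(u)=\frac12\av{u^2}$.

\subsection{Context and background}
KAM theory for equations of KdV type goes back to Kuksin~\cite{Ku}; see also
Kappeler and P\"oschel~\cite{KP}, and Berti, Kappeler and Montalto~\cite{BKM}
for quasi-linear perturbations. These works give finite-dimensional tori of any
size, provided that a small coefficient multiplies the nonintegrable term.
Equation~\eqref{pde} has no such coefficient. For large solutions the quintic
term dominates the cubic one, and mKdV is no longer a good approximation.
We therefore perturb the traveling waves of~\eqref{pde} itself.

\subsection{Statement of the main result}
Let $H^s_0$ be the space of real functions of zero mean with norm
$\|u\|_s^2=\sum_{n>0}\av n^{2s}|u_n|^2$, where $\av n=(1+n^2)^{1/2}$ for an
integer $n$. For each $j\in\N=\{1,2,\dots\}$ and $\mu>0$, Lemma~\ref{waves} gives a
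traveling wave $\phi_{j,\mu}(x+ct)$ of mass $\mu$ and minimal period $2\pi/j$,
with $\max\phi_{j,\mu}<\sqrt{6\mu}$. Define the intervals
\[
 \mathcal M_1=(0,\infty),\qquad
 \mathcal M_j=\{\mu>0:f'(\max\phi_{j,\mu})<j\}\quad(j\ge2).
\]
Each $\mathcal M_j$ contains all small $\mu$, and each $\mu$ lies in $\mathcal M_j$ for large $j$.

\begin{theorem}\label{main}
There is an absolute constant $s_0$ with the following property. Let
$S\subset\N$ be any infinite set and let $j\in S$. For almost every
$\mu\in\mathcal M_j$, every $s\ge2$, every sequence
\[
 0<a_n\le n^{-250(s+s_0)}\qquad(n\in S),
\]
and all sufficiently small $\eps>0$, there is a Borel set
\[
 \mathcal G\subset\mathcal B=\prod_{n\in S}[\eps^2a_n^2/2,\ \eps^2a_n^2],
 \qquad \mathbb P(\mathcal G)\ge1-\eps^{1/100},
\]
where $\mathbb P$ is the product of the uniform measures, such that the following
holds for $\xi\in\mathcal G$. For $\theta\in\T^S$, let $z_\xi(\theta)\in H^s_0$ have
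Fourier coefficients $\sqrt{\mu\delta_{nj}+\xi_n}\,e^{i\theta_n}$ for $n\in S$
and zero for $n\in\N\setminus S$. There exist a continuous map
$U_\xi:\T^S\to H_0^{s+4}$ and frequencies $\varpi(\xi)\in\R^S$ with these properties.
\begin{enumerate}[label=\textup{(\roman*)}]
\item We have $M(U_\xi(\theta))=\mu+\xi_j$,
$\|U_\xi(\theta)-\phi_{j,\mu}(\cdot+\theta_j/j)\|_{s+4}=O(\eps)$, and
\[
 C^{-1}\|z_\xi(\theta)-z_\xi(\theta')\|_s\le\|U_\xi(\theta)-U_\xi(\theta')\|_s
 \le C\|z_\xi(\theta)-z_\xi(\theta')\|_s.
\]
The constant $C$ depends only on $f,j,\mu,s$, and tends to $1$ as $\mu\to0$.
\item For every $\theta$, the curve $U_\xi(\theta+t\varpi(\xi))$ solves~\eqref{pde}
in $C(\R;H_0^{s+4})\cap C^1(\R;H_0^{s+1})$ and is Bohr almost periodic in $H^{s+4}_0$.
\item The frequencies are rationally independent, so each forward orbit is
dense in the torus. For every finitely supported integer vector $k\ne0$, the
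law of $k\cdot\varpi$ has no atoms.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor}
Fix $s\ge2$ and any infinite set $S\subset\N$, for example $S=\N$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item For almost every $m>0$, the sphere $\{M(u)=m\}$ contains tori as in Theorem~\ref{main}.
\item For all $\eps_0,\vartheta\in(0,1)$ there are a box $\prod_{n\in S}[b_n/2,b_n]$
and a Borel subset of probability at least $1-\vartheta$ with the following property.
For $\xi$ in this subset, the straight torus with squared amplitudes $\xi_n$ has an
$e^{1/64}$-bi-Lipschitz image in $H^s_0$ which lies in
$\{\|u\|_{s+4}\le\eps_0\}$, satisfies \textup{(ii)}, and has rationally independent frequencies.
\end{enumerate}
\end{corollary}

Part (b) is \cite[Theorem~1.1]{WY} without its hypothesis $\sum_{n\in S}1/n<\infty$.

\begin{remark}
We call the tori with $S=\N$ full-dimensional because they have no normal sites.
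We do not prove that they fill a set of positive measure in phase space, or that
$|u_n|$ stays comparable to $\sqrt{\xi_n}$ for all $n$ as in~\cite{Bo}. We do not
know whether the null set of masses in Corollary~\ref{cor}(a) can be removed.
\end{remark}

\subsection{Historical remarks on almost periodic solutions}
With external parameters, infinite-dimensional tori were constructed by
P\"oschel~\cite{Po} and Bourgain~\cite{Bo}, among others; see~\cite{TL} for the
question of polynomial decay. The first result without external parameters is due
to Bernier, Gr\'ebert and Robert~\cite{BGR}, for NLS on sparse sites. Bernier and
Procesi~\cite{BP} then allowed arbitrary sites. For unbounded nonlinearities,
sparse tori were obtained by Wu and Yuan~\cite{WY}, and by Huang~\cite{Hu} for
generalized Benjamin--Ono equations. In these four papers the tori lie near a
constant solution. They are built by successive openings of modes, with very
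rapidly decreasing amplitudes. Large quasi-periodic solutions of a nonintegrable
PDE are known in the presence of a rapidly oscillating force~\cite{CMT}.

\subsection{Main difficulties and proof strategy}
Near a large wave the twist matrix is not explicit. It is given by a series with
small divisors, so ordinary analytic continuation in the wave speed is not
available. We continue it through complex speeds and use Privalov's theorem to
carry its nondegeneracy from zero amplitude to almost every amplitude. Boundary
uniqueness theorems were used for small divisors in~\cite{MS,CMS}.

The nonlinearity loses a derivative. We remove its mean transport by a
solution-dependent translation, as in~\cite{St,WY}, and we use a regularizing
normal form in the spirit of~\cite{BGR}. As in~\cite{BP}, the essential estimate is a
bound on the amplitude--frequency map which is uniform in both indices. We
preserve reversibility rather than the symplectic form.

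All modes are then treated in a single iteration. We measure the Fourier blocks of
the perturbation in $\ell^p$ with $p=1/24$. On most parameter cells the resonant
blocks carry so little of this norm that they can be left in the error. This is
reminiscent of the fractional moments of~\cite{AM}.

Sections~\ref{s:waves} and~\ref{s:twist} study the waves and their twist.
Section~\ref{s:reg} regularizes the equation. Section~\ref{s:spaces} introduces
the norms, and Section~\ref{s:prep} prepares the iteration of Section~\ref{s:kam}.
The main theorem is proved in Section~\ref{s:limit}.

\section{Traveling waves}\label{s:waves}

Fix $j$. Put $D=-i\partial_x$ and $\cZ=\Z\setminus\{0,\pm j\}$. Let $E_r$ be the space of
complex functions of zero mean with Fourier support in $r+2j\Z$. A dot over $\phi$,
$\fc$, $d_n$ or $\Delta_k$ denotes $\partial_c$. For a wave $\phi(x+ct)$ set
\[
 L=-\partial_x^2+f'(\phi)-c,\quad \cL=\partial_xL,\quad \fc=c-\av{f'(\phi)},
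 \quad f_2=f''(\phi),\quad f_3=f'''(\phi).
\]
We prove directly the stability properties that we need; see~\cite{Jo} for general criteria.

\begin{lemma}[The waves]\label{waves}
For $c>j^2$ the equation $\phi''=f(\phi)-c\phi$ has a unique even solution
$\phi\in E_j$ which decreases strictly on $[0,\pi/j]$. If $A=\phi(0)$, then $A^2$ and
$\phi/A$ are analytic in $c\in[j^2,\infty)$, and
\[
 \phi=A\cos jx+O(A^3),\qquad c=j^2+\tfrac32A^2+O(A^4).
\]
\begin{enumerate}[label=\textup{(\alph*)}]
\item We have $\av{\phi\dot\phi}>0$ and $A^2<6M(\phi)$, and $A$ and $M(\phi)$ increase from $0$
to $\infty$. Moreover $\dot\fc<0$, and $\dot\fc=-1$ at $c=j^2$.
\item The form $L$ is positive on $E_0$. It is nonnegative on $E_j$, with kernel spanned by $\phi'$.
\item If $f'(A)\le j$ and $0<d<j$, then $L+2j^2dD^{-1}$ is positive on $E_{j-d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The quarter period of the orbit of amplitude $A$ is
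$\int_0^1[c(1-t^2)-2A^{-2}\int_{At}^Af]^{-1/2}dt$. It is analytic in $(c,A^2)$ while
$f(A)/A<c$. Its derivative is negative in $c$ and positive in $A^2$, and it
increases with $A$ from $\pi/(2\sqrt c)$ to $\infty$. Setting it equal to $\pi/2j$
gives the branch, on which $A$ increases, and the expansions follow.

Even and odd functions that are periodic or antiperiodic over $\pi/j$ correspond to
Neumann (N) or Dirichlet (D) conditions at the two ends of $[0,\pi/2j]$.
For ND conditions, $\phi$ is the ground state of $-\partial_x^2+f(\phi)/\phi$, with
eigenvalue $c$. Hence $0\le c-j^2\le f(A)/A$, so $A\to\infty$. Also $L>0$ for ND, and
therefore for DD. Since $L\dot\phi=\phi$, the function $\dot\phi$ has the sign of $\phi$.
As $\phi$ is concave where it is positive, $\av{\phi^2}>A^2/3$. For $u>0$ we have
$u^2f''\ge3(uf'-f)$, and $L\phi=\phi f'(\phi)-f(\phi)$. Thus
\[
 1-\dot\fc=\av{f_2\dot\phi}\ge3A^{-2}\av{\dot\phi\,L\phi}=3A^{-2}\av{\phi^2}>1 .
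\]
The expansions give $\av{f_2\dot\phi}\to2$ as $c\to j^2$. This proves (a).

For DN conditions $\phi'$ is the ground state of $L$. For NN conditions $L$ has at
most one nonpositive direction, by the ND case. Let $\eta$ be the even solution of
$L\eta=0$ with $\phi'\eta'-\phi''\eta=1$. It is positive on $[0,\pi/2j]$, again by the ND
case. The function $\chi=\eta\phi-\phi'\int_0^x\eta$ satisfies the NN conditions, and
\[
 L\chi=-1,\qquad \int_0^{\pi/2j}\chi=2\int_0^{\pi/2j}\eta\phi>0 .
\]
So $\chi$ is a negative direction whose $L$-orthogonal complement consists of the
functions of zero mean. This proves (b).

In (c), the operator is the sum of the multiplier $n^2-j^2+2j^2d/n$ and the potential
$f'(\phi)-c+j^2$, which is bounded by $j$. At $n=\pm j-d$ the multiplier equals
$d^2(3j\mp d)/(j\mp d)\ge2$. At the other modes of $E_{j-d}$ it is at least $3j^2$.
The compression of the potential to the two modes $\pm j-d$ has the same matrix as the
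compression of $L$ to the modes $\pm j$, so it is nonnegative. If $x,y$ are the norms of
the two parts of a function, the form is at least $2x^2-2jxy+(3j^2-j)y^2>0$.
\end{proof}

Fix $I=[j^2,c_1]$, with $f'(A)\le j$ on $I$ if $j\ge2$. By Lemma~\ref{waves}(a), it
suffices to prove Theorem~\ref{main} for almost every $c\in I$. Write
$\|g\|_{(\sigma)}=\sum_d|g_d|e^{\sigma|d|}$.

\begin{lemma}[Floquet basis]\label{floquet}
There are $\sigma>0$ and functions $\Omega_n$ and $\psi_n\in E_n$, $n\in\cZ$, holomorphic in $c$ on a
common neighborhood of $I$, such that
\[
 \cL\psi_n=i\Omega_n\psi_n,\quad \Omega_{-n}=-\Omega_n,\quad \psi_{-n}(x)=\psi_n(-x),\quad
 \av{\psi_{-n}D^{-1}\psi_m}=\delta_{nm}/n .
\]
With $d_n=\Omega_n-n^3+\fc n$ and $p_n=\psi_n\psi_{-n}$, we have
\[
 |d_n|\le C|A|^4/|n|,\qquad \|e^{-inx}\psi_n-1\|_{(\sigma)}\le C|A|^2/|n|,\qquad
 \|p_n-1\|_{(\sigma)}\le C|A|^2/n^2 .
\]
For real $c>j^2$, the $\Omega_n$ and the Fourier coefficients of the $\psi_n$ are real.
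The $\psi_n$, together with $\phi'$ and $\dot\phi$, form after normalization a Riesz basis of the
complexification of each $H^s_0$. The $\psi_n$-coordinate of $\partial_xg$ is $in\av{g\psi_{-n}}$.
\end{lemma}

\begin{proof}
Let $v=f'(\phi)-\av{f'(\phi)}$. For $\psi=\sum_d\gamma_de^{i(n+d)x}$ with $\gamma_0=1$, the
eigenvalue equation is
\[
 \bigl(\Omega-(n+d)^3+\fc(n+d)\bigr)\gamma_d=(n+d)\textstyle\sum_ev_{d-e}\gamma_e .
\]
Let $|n|>N$ with $N$ large, and let $|\Omega-n^3+\fc n|\le|n|$. For $d\ne0$ the factor on the
left is at least $|d|(n^2+(n+d)^2)/4$ in modulus. The contraction principle gives a
holomorphic solution with $\gamma_d=-v_d/(3nd)+O(n^{-2})$ in $\|\cdot\|_{(\sigma)}$.
The leading term is odd in $d$. It therefore cancels in $d_n=n\sum v_{-d}\gamma_d$, in
$p_n$, and in the normalization.

These $\psi_n$ differ from the exponentials by an operator of norm $O(1/N)$. Their
$D^{-1}$-orthogonal complement is thus an invariant space of dimension $2N$,
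holomorphic in $c$. On its intersection with $E_r$, $0\le r<j$, the eigenvalue problem
$L\psi=\Omega D^{-1}\psi$ is a real symmetric pencil, which is definite by
Lemma~\ref{waves}. Rellich's theorem \cite[Chapter~II, \S6]{Ka} gives an analytic real
eigenbasis, orthogonal for $D^{-1}$, on whose elements this form does not vanish.
We label it by its value at $c=j^2$, and use reflection for the remaining indices.

In $E_j$ we have $\cL\phi'=0$ and $\cL\dot\phi=\phi'$. The form $D^{-1}$ is nondegenerate on
the span of these two functions because $\av{\phi\dot\phi}>0$. On the complement $L>0$, and
Rellich's theorem applies again. At $c=j^2$ the eigenvalues $i(n^3-j^2n)$ are simple
within each $E_r$, except for $n=\pm j$, because $n^2+nm+m^2\ge(n-m)^2/4$. Hence
the eigenpairs, and the Riesz projection $\mathsf P$ of $E_j$ at zero, are holomorphic there too.
All eigenfunctions solve an analytic ODE. The factors $|A|^2$ follow from the Schwarz
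lemma, and the factor $|A|^4$ from the formula for $d_n$.
\end{proof}

\section{Nonresonance and twist}\label{s:twist}

For a finitely supported $k\in\Z^\N$ put $\pi(k)=\sum nk_n$, $\av k=1+\sum n|k_n|$ and
$|k'|=\sum_{n\ne j}|k_n|$. Let
\[
 \cK=\{k:\pi(k)=0,\ \textstyle\sum k_n\text{ is even}\},\qquad
 \Delta_k=\sum_{n\ne j}k_n\Omega_n=jk_j\fc+\sum_{n\ne j}k_n(n^3+d_n)\quad(k\in\cK).
\]
We shall use the identity
\begin{equation}\label{cubes}
 (a+b+e)^3-a^3-b^3-e^3=3(a+b)(a+e)(b+e).
\end{equation}

\subsection{Small divisors}
Let $\mathcal O$ be a sufficiently thin open rectangle in the upper half plane with base $I$.

\begin{lemma}\label{divisors}
For almost every $c\in I$ there is $\gamma>0$ such that, for $k\in\cK$ with $0<|k'|\le5$,
\begin{equation}\label{dio}
 |\Delta_k|\ge\gamma\av k^{-6},\qquad\text{and}\qquad |\Delta_k|\ge\gamma\ \text{ if }k_j=0 .
\end{equation}
The $\Delta_k$ with $0<|k'|\le3$ are locally uniformly bounded away from zero in $\mathcal O$.
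If $c_0=j^2$, or if $c_0$ satisfies~\eqref{dio}, then uniformly in these $k$
\begin{equation}\label{cone}
 |\Delta_k(c)|\ge C^{-1}\bigl(\min(1,|\Delta_k(c_0)|)+|c-c_0|\bigr)
 \quad\text{as $c\to c_0$ nontangentially.}
\end{equation}
\end{lemma}

\begin{proof}
If $k_j=0$, then $|k'|=4$. By~\eqref{cubes}, $\Delta_k(j^2)\ne0$, and $\Delta_k\to\infty$ uniformly on
$I$ as $\av k\to\infty$. These $k$ exclude finitely many $c$.
For $k_j\ne0$, the function $\dot\Delta_k/k_j$ lies in the family
\[
 j\dot\fc+t\textstyle\sum l_n\dot d_n,\qquad t\in\{0,\pm1,\pm\frac12,\pm\frac13,\dots\},\quad l_n\in\Z,\quad \sum|l_n|\le5 .
\]
This family is countable and compact in $C(I)$. Its members are analytic and equal $-j$ at
$j^2$. Outside a closed countable set, $|\dot\Delta_k|$ is therefore locally bounded below,
uniformly in $k$. Since $\sum_k\av k^{-6}<\infty$ over the $k$ considered, \eqref{dio} holds almost everywhere.

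Let $|k'|\le3$, so that $k_j\ne0$. For large $|k_j|$ we have $|\dot\Delta_k|\asymp|k_j|$ and
$|\ddot\Delta_k|\le C|k_j|$, since $\dot\fc<0$. As $\Delta_k$ is real on $I$, this gives
$|\operatorname{Im}\Delta_k|\ge C^{-1}|k_j|\operatorname{Im}c$ in $\mathcal O$, and \eqref{cone} follows.
For bounded $k_j$, \eqref{cubes} gives $|\Delta_k|\ge1$ with finitely many exceptions. The
exceptions have no zeros in a thin $\mathcal O$, and they satisfy $\dot\Delta_k(j^2)\ne0$.
\end{proof}

\subsection{The twist matrix}
For $n,m\in\cZ$ with $n+m\ne0$, let $w_{n,m}\in E_{n+m+j}$ solve
\begin{equation}\label{wnm}
 (i\Omega_n+i\Omega_m-\cL)w_{n,m}=\partial_x(f_2\psi_n\psi_m),\qquad\text{and set}\qquad
 \Gamma^{n,m}=\av{f_2\psi_{-n}\psi_{-m}w_{n,m}} .
\end{equation}
For distinct $n,m\in\N\setminus\{j\}$ put $\Gamma_{mn}=\Gamma^{n,m}+\Gamma^{n,-m}$ and
$\Gamma_{nn}=\frac12\Gamma^{n,n}$. Put $\Gamma_{mn}=0$ if $j\in\{m,n\}$, and $p_j=0$. With $L^{-1}$ taken on
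even functions in $E_j$, define
\[
 W_j=f_2\dot\phi,\qquad W_m=f_3p_m-f_2L^{-1}(f_2p_m)\quad(m\ne j),
\]
\begin{equation}\label{B}
 g_m=\av{W_m},\qquad
 B_{mn}=\av{(W_m-\delta_{mj})(p_n-1)}-\tfrac12\delta_{mn}\av{f_3p_n^2}+\Gamma_{mn}\qquad(m,n\in\N).
\end{equation}
Proposition~\ref{bnf} identifies these numbers with derivatives of the frequencies. Write
$B=\kappa\,\mathrm{Id}+K$, where $\kappa=-\frac12\av{f_3}\le-6$ on $I$.

\begin{lemma}\label{Kbound}
The vector $g\in\ell^\infty$ is holomorphic near $I$. The matrix $K$ is holomorphic in $\mathcal O$ for the
norm $\sum_n\sup_m|K_{mn}|$. If $c_0$ satisfies~\eqref{dio}, then
$|K_{mn}(c_0)|\le Cn^{-9/8}$, and $K(c_0)$ is the nontangential limit of $K$.
A nontangential limit also exists at $j^2$. There
\begin{equation}\label{B0}
 B_{jj}=-1,\quad B_{mj}=12,\quad B_{mm}=-6,\quad g_j=2,\quad g_m=-12\qquad(m\ne j),
\end{equation}
and the other entries of $B$ vanish.
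\end{lemma}

\begin{proof}
The lowest eigenvalue of $L$ on even functions in $E_j$ is $3A^2+O(A^4)$, and $f_2=12\phi+O(A^3)$.
So the $W_m$ are holomorphic and uniformly bounded near $I$. Since $L^{-1}\phi=\dot\phi$, we have
$g_m\to12-12\cdot2$ as $A\to0$, for $m\ne j$. In view of Lemma~\ref{floquet}, it remains to show that
\begin{equation}\label{Gbound}
 |\Gamma_{mn}|\le Cn^{-9/8}m^{-1/2}
\end{equation}
uniformly on the approach regions and on compact subsets of $\mathcal O$, and that each entry
converges, with limit zero at $j^2$.

Let $G_r=\av{f_2\psi_n\psi_m\psi_{-r}}$ and $l=r-n-m$, so that $|G_r|\le C|A|e^{-\sigma|l|}$. Then
\[
 \Gamma^{n,m}=\sum_{r\equiv n+m+j\ (2j)}\frac{rG_r^2}{\Omega_n+\Omega_m-\Omega_r}+\text{(contribution of $\mathsf P$)}.
\]
All denominators are of the form $\Delta_k$ with $|k'|\le3$. The projection $\mathsf P$ contributes only if
$n+m\in2j\Z$. In that case $\Omega_n+\Omega_m\ne0$ at $j^2$, and $|\Omega_n+\Omega_m|\ge(n^2+m^2)/C$.
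Its contribution is thus $O(|A|^2/(n^2+m^2))$.

The terms $r=n$ and $r=m$ are odd under $m\mapsto-m$, so they cancel in $\Gamma_{mn}$. In $\Gamma_{nn}$
this term is exponentially small in $n$. For the other terms, \eqref{cubes} shows that the denominator is
\[
 -3(n+m)(n+l)(m+l)+O(\av l^3).
\]
Its modulus is at least $|nmr|/(C\av l^3)$, unless $|nmr|\le C\av l^6$. In the latter case we use
Lemma~\ref{divisors}; near $j^2$ the factor $|A|^2$ in $G_r^2$ compensates for the lower bound
$|c-j^2|/C$. Each term is therefore $O(e^{-\sigma|l|}/|nm|)$. This proves \eqref{Gbound} for $m\ge n^{1/4}$.

For $|m|\le n^{1/4}$ write $r=n+d$. The terms with $|d|>2n^{1/4}$ are negligible. For the others, with $d\ne0$,
\[
 \frac r{\Omega_n+\Omega_m-\Omega_r}=-\frac1{3nd}+O(n^{-2}),\qquad
 G_r=(f_2\psi_m)_d+O(e^{-\sigma|l|}/n).
\]
They add up to $-(3n)^{-1}\sum_{d\ne0}(f_2\psi_m)_d^2/d+O(n^{-2})$. The main term is odd in $m$.
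Hence $\Gamma_{mn}=O(n^{-2})$, which completes the proof of~\eqref{Gbound}.

By dominated convergence we may take limits term by term. Let $c\to j^2$. If $|l|=j$, the
denominator tends to $-3(n+m)(n+l)(m+l)\ne0$. If $|l|\ne j$, then $G_r^2=O(A^6)$. In both cases the term tends to zero.
\end{proof}

\begin{proposition}[Transversality]\label{twist}
For almost every $c\in I$ there are $\gamma>0$ and $n_0\ge j$ with the following properties. Write
$w=(nk_n)_n$ for a finitely supported $k\in\Z^\N$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $\cT$ is finite, $S\cap[1,n_0]\subset\cT\subset S$ and $\sum_{n\notin\cT}|k_n|\le5$, then
$\max_{m\in\cT}|(Bw)_m|\ge\gamma\max_{n\in\cT}|w_n|$.
\item If $k$ is supported in $S$, then
$\sup_{m\in S}|(Bw)_m+\pi(k)g_m|\ge\gamma(|\pi(k)|+\|w\|_\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $B_S,g_S$ be the restrictions to $S$. The determinant $\mathfrak d=\det(B_S/\kappa)$ and the
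operator $\mathfrak dB_S^{-1}$ on $\ell^\infty(S)$ are analytic functions of $(\kappa,K)$ in the norm of
Lemma~\ref{Kbound}. The operator $B_S$ is invertible exactly when $\mathfrak d\ne0$. Fix a Banach limit
$\mathrm{LIM}$ on $\ell^\infty(S)$. For the values~\eqref{B0}, $B_S$ is invertible, $B_S^{-1}g_S$ is the
constant sequence $-2$, and $(Bw)|_S\ne0$ whenever $k|_S\ne0$. So none of the holomorphic functions
\[
 \mathfrak d,\qquad \mathrm{LIM}(\mathfrak dB_S^{-1}g_S),\qquad (Bw)|_S\quad(k|_S\ne0)
\]
vanishes identically in $\mathcal O$. Privalov's theorem \cite[Chapter~III]{Ko} states that a holomorphic
function with nontangential limit zero on a boundary set of positive length is identically zero.
Thus these countably many functions are all nonzero at almost every $c\in I$. Fix such a $c$ satisfying~\eqref{dio}.

Apply $B_S^{-1}$ to the vector in (b). We obtain $w+\pi(k)B_S^{-1}g_S$. Its Banach limit controls $\pi(k)$,
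and then its norm controls $w$. This proves (b).

Suppose that (a) fails for $\gamma=1/i$ and $n_0=i$, with data $\cT_i,w^i$. Put $N_i=\max_{\cT_i}|w_n^i|\ge1$ and
$v^i=w^i/N_i$. Along a subsequence, $v^i\to v$ pointwise. We have $|v^i_n|\le1$ on $\cT_i$ and
$\sum_{n\notin\cT_i}|v^i_n|/n\le5$, so the bound on $K$ gives $Kv^i\to Kv$ in $\ell^\infty$. Therefore
$\max_{m\in\cT_i}|\kappa v^i_m+(Kv)_m|\to0$. It follows that $(Bv)|_S=0$ and
$\max_{\cT_i}|v^i-v|\to0$. In particular $\sup_S|v|=1$. If $N_i$ is unbounded, then $v$ is supported in $S$,
contrary to $\mathfrak d\ne0$. Otherwise $v$ is a multiple of $(nk_n)$ for a finitely supported integer
vector with $k|_S\ne0$, which has also been excluded.
\end{proof}

From now on $c$ is fixed as in Lemma~\ref{divisors} and Proposition~\ref{twist}. Constants may depend on it.

\section{Regularizing normal form}\label{s:reg}

\subsection{Coordinates near the wave}
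Write
\[
 u=(\phi+w)(\cdot+\beta),\qquad w=y\dot\phi+\sum_{n\in\cZ}v_n\psi_n,\qquad v_0=M(u)-M(\phi).
\]
Since $\av{\phi\psi_n}=0$, the relation $y\av{\phi\dot\phi}+\frac12\av{w^2}=v_0$ determines $y$ as an analytic
function of $v=(v_n)_{n\in\cZ\cup\{0\}}$. Put $G=f(\phi+w)-f(\phi)-f'(\phi)w$. With $\beta_t=c+b$, equation~\eqref{pde} reads
$w_t=\cL w+\partial_x(G-bw)-b\phi'$. Its components along $\phi'$ and $\psi_n$ give
\begin{equation}\label{reduced}
 b=\frac{y\av{\phi\dot\phi}+\av{\dot\phi G}}{\av{\dot\phi(\phi+w)}},\qquad
 \partial_tv_n=i\Omega_nv_n+X_n(v),\qquad X_n=in\av{(G-bw)\psi_{-n}} .
\end{equation}
The component along $\dot\phi$ is then equivalent to $\partial_tv_0=0$. Set $\Omega_0=0$ and $X_0=0$.

Let $V=f'(\phi+w)-f'(\phi)-b$, with Fourier coefficients $V_d$. For $n,a\in\cZ$,
\begin{equation}\label{dX}
 \partial_aX_n=in\av{V\psi_a\psi_{-n}}+in\av{V\dot\phi\psi_{-n}}\partial_ay-in\av{w\psi_{-n}}\partial_ab,
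 \qquad \partial_ay=-\frac{\av{w\psi_a}}{\av{\dot\phi(\phi+w)}} .
\end{equation}

A monomial $v^J$ is indexed by a multiset $J$ in $\cZ\cup\{0\}$, with cardinality $|J|$ and sum $\Sigma J$.
We write $g_J$ for its coefficient in a series $g$, and $\tilde g_J$ for this coefficient divided by the number
of orderings of $J$. The coefficients $X_{n,J}$ are imaginary, and $X_{-n,-J}=-X_{n,J}$. The symmetry
$u\mapsto-u(\cdot+\pi/j)$ shows that they vanish unless $(n-\Sigma J)/j$ is an integer whose parity is opposite to that of
the number of nonzero entries of $J$. The construction below preserves these symmetries.

For a vector field, define the majorant
\[
 \underline X(t)=\sum_qt^q\sup_{|J|=q}\sum_n|\tilde X_{n,J}|e^{\sigma|n-\Sigma J|}.
\]
Then $\underline{X\circ Y}\ll\underline X(\underline Y)$, where $\ll$ is the coefficientwise order. Let $D$ multiply the
$n$th component by $n$. By Lemma~\ref{floquet}, $\underline{D^{-1}X}$ converges near $0$ for small $\sigma$, and it is $O(t^2)$.

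We write $g=O_n(\tau)$ if $|\tilde g_J|\le\tau C^{|J|+1}e^{-\sigma|n-\Sigma J|}$, with $C$ and $\sigma>0$ independent of all indices.
Such bounds are stable under products, derivatives and convolution in the subscript, after decreasing $\sigma$.
We often omit the subscript. Fix a large constant $K_0$ and put $\Pi(J)=\prod_{a\in J}K_0\av a$. The multinomial theorem and
$\sum\av a^{-2}<\infty$ give
\begin{equation}\label{mult}
 |g_J|\le C^{|J|}\Pi(J')^2|\tilde g_J|\qquad\text{if $J'$ is $J$ with at most three entries deleted.}
\end{equation}

\subsection{Elimination of the nonresonant terms}
Let $\cN$ be the set of $(n,J)$ such that
\[
 |J|\ge2,\qquad n\notin J,\qquad \Pi(J)\av{n-\Sigma J}^3\le|n|^{5/2}.
\]
Write $\Omega_J=\sum_{a\in J}\Omega_a$, and list $J$ as $J_1,J_2,\dots$ in order of decreasing modulus.

\begin{lemma}[Dispersion]\label{disp}
On $\cN$ we have $|J|\le|n|\le3|J_1|$ and $|\Omega_J-\Omega_n|\ge|nJ_1(n-J_1)|$.
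\end{lemma}

\begin{proof}
Let $l=n-\Sigma J$. We have $|n|\ge K_0^{4/5}$, $|J|\le\log|n|$, and $|l|,|J_i|\le|n|^{5/6}$ for $i\ge3$. Hence $|J_1|\ge|n|/3$.
Put $t_0=n$ and $t_i=t_{i-1}-J_i$, so that $t_1\ne0$ and $t_{|J|}=l$. Then
\[
 n^3-\textstyle\sum_iJ_i^3-l^3=3\sum_it_{i-1}J_it_i .
\]
For $i\ge2$ we have $|t_{i-1}|\le|t_1|\prod_{1<a<i}2\av{J_a}$ and $|t_i|\le\av l\prod_{a>i}2\av{J_a}$. So the terms with $i\ge2$
total at most $|t_1|\av l\Pi(J)/|J_1|\le3|t_1||n|^{3/2}$. Also $|l|^3\le3|n|^{3/2}$, and the lower order parts of the
frequencies contribute $O(|l|+|J|)$. The term $3nJ_1t_1$ dominates if $K_0$ is large.
\end{proof}

For an absolute constant $\delta\in(0,1)$, determined below, and $n,m\in\N$, put
\[
 e_{nm}=\begin{cases}n,&m=n,\\ 1,&m\ne n,\ n/2\le m\le2n,\\ n^{-\delta},&\text{otherwise.}\end{cases}
\]
The point of these weights is that
\begin{equation}\label{esum}
 \sup_m\sum_ne_{nm}/n<\infty,\qquad e_{nm}\le1\quad(n\ne m).
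\end{equation}

\begin{proposition}[Regularization]\label{reg}
There is a change of variables $v=\zeta+h(\zeta)$, with $h_0=0$ and convergent majorant $\underline h=O(t^2)$,
which transforms~\eqref{reduced} into
\[
 \partial_t\zeta_n=i(\Omega_n+nV_0)\zeta_n+R_n(\zeta).
\]
Here $V$ and $b$ are regarded as series in $\zeta$. We have $V_0,b=O_0(1)$, $R_n=O_n(|n|)$, and $R_{n,J}=0$ on $\cN$.
There are absolute constants $C_0,\delta$ such that
\begin{equation}\label{diag}
 |R_{n,\{n\}\cup J}|\le C^{|J|}\Pi(J')^{C_0}e^{-\sigma|\Sigma J|}\times
 \begin{cases}|n|^{-\delta},&J=J',\\ e_{|n|m},&J=J'\cup\{m,-m\},\ m>0.\end{cases}
\end{equation}
\end{proposition}

\begin{proof}
\textit{1. Convergence.} Let $i\Omega\zeta+Z$ be the new field. The conjugacy equation is
\begin{equation}\label{conj}
 Y=X(\zeta+h)-dh\cdot Z,\qquad Y_{n,J}:=Z_{n,J}+i(\Omega_J-\Omega_n)h_{n,J}.
\end{equation}
We solve it degree by degree, with $h$ supported on $\cN$ and $Z$ off $\cN$. Let $\mathsf y=\underline{D^{-1}Y}$.
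Lemma~\ref{disp} gives $|h_{n,J}|\le|Y_{n,J}|/|nJ_1|$. In $dh\cdot Z$, the factor $1/|J_1|$ absorbs the growth of $Z$, and
$D^{-1}$ absorbs the number $|J|\le|n|$ of differentiated positions. Hence
\[
 \mathsf y\ll\underline{D^{-1}X}(t+\mathsf y)+\mathsf y^2/t,\qquad \mathsf y=O(t^2).
\]
By the analytic implicit function theorem, applied to $\mathsf y/t$, the series $\mathsf y$ converges. Consequently
\begin{equation}\label{crude}
 Z_n=O(|n|),\quad h_n=O(1/|n|),\quad \partial_ah_n=O(1/|a|),\quad (dh\cdot Z)_n=O(1).
\end{equation}
Set $R_n=Z_n-inV_0\zeta_n$. Only~\eqref{diag} remains to be proved, and we may take $n>0$. If $J$ contains $n$ or $-n$, then either
$n\le\Pi(J')$ or $m=n$, and \eqref{diag} follows from \eqref{crude} and~\eqref{mult}. So assume that $\pm n\notin J$.

\medskip\noindent\textit{2. A uniform bound.} Let $H_{na}=\partial_aX_n(\zeta+h)$. Since $\partial_nh_n=0$, \eqref{conj} shows that
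$R_{n,\{n\}\cup J}$ is the coefficient of $\zeta^J$ in
\begin{equation}\label{three}
 (H_{nn}-inV_0)+\sum_{a\ne n}\bigl(H_{na}\,\partial_nh_a-\partial_ah_n\,\partial_nZ_a\bigr).
\end{equation}
By Lemma~\ref{floquet} and~\eqref{crude}, $\av{w\psi_{-n}}=\zeta_n+O(1/|n|)$. For $|a|\asymp n$, \eqref{dX} and \eqref{conj} thus give
\begin{equation}\label{toep}
 H_{na},\ \partial_aY_n=inV_{n-a}+O(1)\qquad\text{modulo multiples of $\zeta_n$ and $\zeta_{-a}$}.
\end{equation}
In general $H_{na}=O(n)$. It follows that \eqref{three} is $O_0(1)$ on the monomials considered. This proves \eqref{diag} when $n/2\le m\le2n$.

\medskip\noindent\textit{3. The cancellation.} Now let either $J=J'$ and $\nu=n$, or $m\notin[n/2,2n]$ and $\nu=\min(n,m)$. We claim that
\begin{equation}\label{gain}
 |R_{n,\{n\}\cup J}|\le C^{|J|}\Pi(J')^{C_1}/\nu
\end{equation}
with an absolute $C_1$. In $H_{nn}-inV_0$, the first term of~\eqref{dX} gives $in\av{V(p_n-1)}=O(1/n)$.
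In the other two terms each factor has subscript $\pm n$, while every partial sum of $J$ is at distance at least
$n/2-\Pi(J')$ from $\pm n$. The exponential decay and the bound of step~2 give \eqref{gain} for these terms.

A term of the sum in~\eqref{three} is specified by $a=n+d$ and a splitting $J=J^1\cup J^2$ between the two factors. Put
\[
 l_1=-d-\Sigma J^1,\qquad l_2=d-\Sigma J^2,\qquad \Lambda=\Pi(J')\av{l_1}\av{l_2}.
\]
Every estimate below carries the factor $C^{|J|}\Pi(J')^2e^{-\sigma(|l_1|+|l_2|)}$, which allows us to sum it. Each term is $O(1)$, so we may
restrict ourselves to $\Lambda\le\nu^{1/10}/C$.

Suppose that $m$ and $-m$ lie in different factors. By Lemma~\ref{disp}, the coefficient of $\partial_nh_a$ is then $O(1/(nm))$ and that of
$\partial_ah_n$ is $O(1/(|a|m))$. Both products are $O(1/m)$.

Otherwise $0<|d|\le2\Lambda$, and the pair cancels in the divisors. These equal $3n^2d$ for $h_n$ and $-3n^2d$ for $h_a$, up to
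$O(n\Lambda^3)$. Let $\chi_1$ and $\chi_2$ be the indicators of $(n,\{a\}\cup J^1)\in\cN$ and $(a,\{n\}\cup J^2)\in\cN$.
By~\eqref{toep}, the term equals
\[
 -\frac i{3d}(V_{-d})_{J^1}(V_d)_{J^2}\bigl[\chi_2+\chi_1(1-\chi_2)\bigr]+O(\Lambda^4/n).
\]
The term vanishes if $J^1$ or $J^2$ is empty. If neither is empty, then $\chi_i=1$ for a factor which does not contain the pair, so the
square bracket equals $1$. The main terms now cancel under $(d,J^1,J^2)\mapsto(-d,J^2,J^1)$, which preserves $\Lambda$. This proves~\eqref{gain}.

When there is a pair, we may also apply \eqref{gain} with $J$ in place of $J'$. This gives the factor $m^{2C_1}/n$ in place of $1/\nu$.
The smaller of the two is at most $n^{-2\delta}$, where $2\delta=1/(2C_1+1)$. The geometric mean with the bound of step~2 is~\eqref{diag}.
\end{proof}

\subsection{Removal of the transport}
Split $\beta=\theta_0+\vartheta$, where $\partial_t\theta_0=\av{f'(u)}$ and hence $\partial_t\vartheta=\fc-V_0$. Put
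\[
 z_n=e^{in\vartheta}\zeta_n\ \ (n\in\cZ),\qquad z_{\pm j}=e^{\pm ij\vartheta},\qquad
 \xi_j=\zeta_0,\qquad \xi_n=z_nz_{-n}\ \ (n\in\N\setminus\{j\}).
\]
We regard vector fields as derivations. A \emph{rotation} $N$ with frequencies $\omega(\xi)$ is defined by
$N\theta_0=\omega_0$, $Nz_{\pm n}=\pm i\omega_nz_{\pm n}$ and $N\xi=0$. The equation becomes the field $N^0+P^0$, where
\begin{equation}\label{P0}
\begin{gathered}
 \omega^0_0=\av{f'(\phi)},\qquad \omega_j^0=j\fc,\qquad \omega^0_n=\Omega_n+n\fc,\\
 P^0\theta_0=V_0+b,\qquad P^0z_{\pm j}=\mp ijV_0z_{\pm j},\qquad P^0z_n=e^{in\vartheta}R_n,\qquad P^0\xi_j=0 .
\end{gathered}
\end{equation}
For $k\in\cK$ we have $k\cdot\omega^0=\Delta_k$; the index $0$ does not enter this product. The field is real on
$\{\theta_0,\xi\text{ real},\ z_{-n}=\bar z_n\}$. It is also reversible: it changes sign under
$(\theta_0,z_n,\xi)\mapsto(-\theta_0,z_{-n},\xi)$. A real solution gives a solution of~\eqref{pde} through
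\begin{equation}\label{U}
 u=\mathcal U(\theta_0,z,\xi)=\bigl(\phi+w(\zeta+h(\zeta))\bigr)(\cdot+\theta_0+\vartheta).
\end{equation}
This expression depends only on $\xi_j$ and on $\hat z=(e^{in\theta_0}z_n)_{n\ne0}$.

\section{Spaces of vector fields}\label{s:spaces}

\subsection{Norms}
Put $\alpha=s+s_0$ and $p=1/24$. A function has \emph{type} $k$ if it equals $g(\xi)z^k$, where
$z^k=\prod_{n\in\N}z_{n\operatorname{sgn}k_n}^{|k_n|}$. Products are reduced by $z_nz_{-n}=\xi_n$ for $n\ne j$, and by $z_jz_{-j}=1$.
The symbol $\partial_m$ now denotes the derivative of the coefficient $g$ in $\xi_m$.
A vector field has type $k$ if it adds $k$ to the type of each coordinate, where $\theta_0$ and $\xi_n$ have type zero.
We consider fields $X=\sum_{k\in\cK}X_k$ which respect the above relations, do not depend on $\theta_0$, and satisfy $X\xi_j=0$.
The field $P^0$ is of this form. The block of type zero of a real reversible field is a rotation with real frequencies.

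The norms depend on a center $\xi^*\ge0$, numbers $\rho,\lambda\in(0,1]$, and radii satisfying
\[
 \rho_n=\rho n^{-2\alpha},\qquad r_j=1,\qquad r_n^2\ge\xi_n^*+\rho_n\ \text{ and }\ r_n\ge\lambda n^{-\alpha}\quad(n\ne j).
\]
To the coordinates $a=\theta_0,z_{\pm n},\xi_n$ we attach the scales $R_a=1,r_n,\rho_n$ and the indices $n_a=1,n,n$.
Let $|x|_\infty=\sup_a|x_a|/R_a$. For $0<\sigma\le1$, let $\mathcal D_\sigma$ be the polydisc
\[
 \sup_n|z_{\pm n}|/r_n<e^\sigma,\qquad \sup_n|\xi_n-\xi_n^*|/\rho_n<e^{\sigma-1},
\]
in which $\theta_0,z,\xi$ are independent complex variables. For holomorphic $g$, let $|gz^k|_\sigma$ be the supremum on $\mathcal D_\sigma$.
Let $|gz^k|^\circ_\sigma$ be the same supremum with the $\xi$-radii halved. Both are submultiplicative for the reduced product.
For $X$ of type $k$ put
\[
 |X|_\sigma=\sup_a\frac{n_a^\delta|Xa|_\sigma}{R_a},\qquad
 |X|'_\sigma=\sup_{m\ne j,\ k_m=0}\ \sup_{a\ne\xi_m}\frac{\rho\,|\partial_m(Xa)|^\circ_\sigma}{e_{n_am}R_a},
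\]
and for a general field put
\[
 \|X\|_{\sigma,t}^p=\sum_k\Bigl(\av k^{t+\alpha}|X_k|_\sigma+\av k^{t-\alpha}|X_k|'_\sigma\Bigr)^p,\qquad \|X\|_\sigma=\|X\|_{\sigma,0}.
\]
The $p$th power of this quasi-norm is subadditive. For the Lipschitz estimate we also need
\[
 |x|_*=\inf\bigl\{\lambda^{-1}\|x'\|_s+|x''|_\infty:\ x=x'+x'',\ x'\text{ has only $z$-components}\bigr\},
\]
where $\|x'\|_s$ is the Sobolev norm of the sequence $x'$.

\subsection{Brackets and flows}
\begin{lemma}\label{bracket}
Let $0<\sigma'<\sigma\le1$, $\tau=\sigma-\sigma'$ and $t\ge0$. With constants independent of the center and the radii,
\[
 \|[X,Y]\|_{\sigma',t}\le C\tau^{-1}\|X\|_{\sigma,t}\|Y\|_{\sigma,t}.
\]
If $\|F\|_{\sigma,t}\le\tau/C$, then for $|c_i|\le1$
\[
 \Bigl\|\sum_{i\ge1}\frac{c_i}{i!}\ad_F^iX\Bigr\|_{\sigma',t}\le C\tau^{-1}\|F\|_{\sigma,t}\|X\|_{\sigma,t}.
\]
The time-one map $\Phi:\mathcal D_{\sigma'}\to\mathcal D_\sigma$ of $F$ satisfies $|\Phi-\mathrm{id}|_\infty\le\|F\|_\sigma$. The operator
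$d\Phi-\mathrm{Id}$ has norm at most $C\|F\|_\sigma/\tau$, both for $|\cdot|_\infty$ and for $|\cdot|_*$.
\end{lemma}

\begin{proof}
Let $X,Y$ have types $k,l$. For a function $g$ of one type, Cauchy's estimate in $\xi$ and the inequality $xe^{-\tau x}\le1/\tau$ give
$|Xg|_{\sigma'}\le C\tau^{-1}|X|_\sigma|g|_\sigma$. The same holds for $|\cdot|^\circ$. Since $[X,Y]a=X(Ya)-Y(Xa)$, we get
$|[X,Y]|_{\sigma'}\le C\tau^{-1}|X|_\sigma|Y|_\sigma$.

Let $m\ne j$ and $k_m+l_m=0$. If $k_m\ne0$, Cauchy's estimate from the full to the half polydisc bounds $\rho\partial_m$ by
$Cm^{2\alpha}\le C\av k^\alpha\av l^\alpha$. If $k_m=l_m=0$ and $a\ne\xi_m$, then no factor $\xi_m$ arises from a reduction in $X(Ya)$.
The Leibniz rule therefore applies to $\partial_m$, and gives four kinds of terms.
\begin{itemize}
\item If $\partial_m$ falls on $Ya$, the bound is $C\tau^{-1}|X||Y|'$.
\item The term $\partial_m(X\xi_m)\,\partial_m(Ya)$ is bounded by $C|X||Y|'$, since $|\partial_m(X\xi_m)|^\circ\le C|X|$.
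\item The component $Xz_{\pm m}$ occurs only if $a=z_{\pm m}$. Its derivative then has the required weight $e_{mm}$, and gives $C|X|'|Y|$.
\item The other components of $\partial_mX$ have weights $e_{nm}\le1$, and give $C\tau^{-1}|X|'|Y|$.
\end{itemize}
Now use $\av{k+l}^{\pm\alpha}\le\av k^{\pm\alpha}\av l^{\alpha}$, together with its symmetric version, and sum the $p$th powers over $k,l$.
This proves the bracket estimate. Iterating it with losses $\tau/i$ bounds $\ad_F^iX/i!$ by a geometric sequence.

The field $F$ is holomorphic on $\mathcal D_\sigma$ with $|F|_\infty\le\|F\|_\sigma$, which gives the statements for $|\cdot|_\infty$.
The variable $z_{\pm n}$ occurs in $F_ka$ only if $k_n\ne0$ or $a=z_{\pm n}$. In the first case $1/r_n\le\av k^\alpha/\lambda$.
Hence $dF\,x'$ is the sum of a diagonal operator of norm $\le\|F\|_\sigma$ applied to $x'$, and a vector with
$|\cdot|_\infty\le C\tau^{-1}\|F\|_\sigma\lambda^{-1}\|x'\|_s$. Gronwall's inequality gives the bound for $|\cdot|_*$.
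\end{proof}

The flow of $F$ preserves the relations $z_nz_{-n}=\xi_n$ and $z_jz_{-j}=1$. On the set that they define, $\Phi^*X=e^{\ad_F}X$.
This remains true when $X$ contains the unbounded rotation $N^0$, provided that $[N^0,F]$ has finite norm. Indeed, the flow
$\mathcal R^t$ of $N^0$ is an isometry of $\mathcal D_\sigma$, and $\mathcal R^{-t}\Phi\mathcal R^t$ is the time-one map of
$\sum_ke^{it\Delta_k}F_k$, which is then $C^1$ in $t$. Accordingly, a solution will mean a curve $x(t)$ for which $\mathcal R^{-t}x(t)$ is $C^1$ in
$|\cdot|_\infty$. Our generators will be real and invariant under the reversing involution, so they preserve reality and reversibility.

\section{Preparatory normal form}\label{s:prep}

In this section $\xi^*=0$, $\rho=\lambda^2$, and $r_n=\lambda n^{-\alpha}$ for $n\ne j$.

\begin{lemma}[The initial perturbation]\label{initial}
If $s_0$ is a large absolute constant, then $\|P^0\|_{\sigma,20}<\infty$ for small $\lambda$ and $\sigma$.
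\end{lemma}

\begin{proof}
Since $\rho_n=r_n^2$ for $n\ne j$, the components $P^0\xi_n$ are controlled by $P^0z_{\pm n}$. Consider a monomial in a block of type $k$.
Its coefficient decays exponentially in $k_j$, and each variable carries a factor $\lambda$. We may therefore ignore powers of $\av{k_j}$ and
factors $C^{|J|}$; we write $\lesssim$ for inequalities up to such factors. With $Q=\Pi(J)$, the monomial $\zeta^J$ has norm $\lesssim Q^{-\alpha}$.

For $(V_0)_J$, $b_J$ and $R_{n,\{n\}\cup J}$ we have $|\Sigma J|=j|k_j|$. Thus $|J_1|\lesssim Q/\av{J_1}$ and $\av k\lesssim Q^{1/2}$.
By \eqref{diag} and~\eqref{mult}, the contribution to $\av k^\alpha|P^0_k|$ is $\lesssim Q^{C_0-\alpha/2}$; we take $C_0\ge2$.
For $R_{n,J}$ with $n\notin J$, the condition $(n,J)\notin\cN$ gives $|n|\lesssim Q^{2/5}$, and again $\av k\lesssim Q^{1/2}$. The contribution is
\[
 \lesssim Q^{\alpha/2}|n|^{\alpha+2}Q^{2-\alpha}\lesssim Q^{3-\alpha/10}.
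\]

In $|P^0_k|'$ the derivative deletes a pair $\{m,-m\}$ from $J$ and leaves $J'$. Now put $Q=\Pi(J')$, so that $\av k\lesssim Q$.
The bounds \eqref{diag} and \eqref{mult} are uniform in $m$. In the first group of cases the contribution is $\lesssim Q^{C_0-\alpha}$.
If $n\notin J$, then $|n|\le\av k$, and the contribution to $\av k^{-\alpha}|P^0_k|'$ is
$\lesssim\av k^{-\alpha}|n|^{\alpha+2}Q^{2-\alpha}\lesssim Q^{4-\alpha}$.

Given $k$ and the component, $J$ or $J'$ is determined up to opposite pairs and zeros, over which these bounds are summable.
In all cases $\prod_{n\ne j}(2n)^{|k_n|}\lesssim Q^2$. For large $s_0$, the $k$th term of $\|P^0\|^p_{\sigma,20}$ is thus at most
$Ce^{-|k_j|/C}\prod_{n\ne j}(2n)^{-2|k_n|}$, which is summable.
\end{proof}

Give $z_n$ ($n\in\cZ$) weight one, $\xi_n$ weight two, and $\theta_0,z_{\pm j}$ weight zero. A field has \emph{degree} $d$ if it raises
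weights by $d$. By the Schwarz lemma, applied to each block, a field of finite norm with no terms of degree below $d$ has norm $O(\lambda^d)$.

\begin{proposition}[Birkhoff normal form]\label{bnf}
There are generators $F^d$ of degrees $d=1,2,3$, with $\|F^d\|_\sigma=O(\lambda^d)$, whose time-one maps give
\[
 (\Phi^1\circ\Phi^2\circ\Phi^3)^*(N^0+P^0)=N^0+N^T+P,\qquad \|N^T\|_\sigma=O(\lambda^2),\quad \|P\|_\sigma=O(\lambda^4).
\]
The map $\Phi^1$ preserves $\hat z_j$. The rotation $N^T$ has frequencies $\sum_mT_{nm}\xi_m$, $n\ge0$. Proposition~\ref{twist} holds with
$\sum_{n\ge1}k_nT_{nm}$ and $T_{0m}$ in place of $(Bw)_m$ and $g_m$.
\end{proposition}

\begin{proof}
The field $P^0$ starts in degree one. A block of degree $d$ has $|k'|\le d+2$, and a block of type zero has even degree.
Successively for $d=1,2,3$, divide the blocks of degree $d$ and type $k\ne0$ by $i\Delta_k$ to obtain $F^d$.
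By~\eqref{dio}, each step lowers $t$ by $6$. Lemmas~\ref{initial} and~\ref{bracket} give the normal form, with smaller $\sigma$ and $\lambda$.
Since $P^0\beta=b$ has no terms of weight one, $F^1\beta=0$.

It remains to identify $T$. Let $\omega=\omega^0+T\xi$, and define $\beta,\zeta$ from the new coordinates by the same formulas as before.
By translation invariance, $u=(\phi+\tilde w(\zeta))(\cdot+\beta)$, where $\tilde w=\sum\zeta_n\psi_n+\cdots$. Put
\[
 c_*=\omega_0+\omega_j/j-c,\qquad \tilde\Omega_{\pm n}=\pm(\omega_n-n\omega_j/j),\qquad\text{so that}\qquad
 \omega_n=\tilde\Omega_n+n(c+c_*-\omega_0).
\]
Up to and including weight three, the conjugacy reads
\begin{equation}\label{lind}
 \sum_ni\tilde\Omega_n\zeta_n\partial_{\zeta_n}\tilde w
 =\cL\tilde w+\partial_x\bigl(\tfrac12f_2\tilde w^2+\tfrac16f_3\tilde w^3-c_*(\phi+\tilde w)\bigr).
\end{equation}
We have $c_*=\sum\mathsf c_m\xi_m$ with bounded $\mathsf c_m$. The coefficient $w_0\in E_j$ of $\xi_j$ satisfies $\cL w_0=\mathsf c_j\phi'$ and
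$\av{\phi w_0}=1$. Hence $\mathsf c_j\ne0$, and we may use $c_*$ as a variable in place of $\xi_j$.

In these variables, \eqref{lind} in weight two determines the following coefficients of $\tilde w$. That of $\zeta_n\zeta_m$, $n+m\ne0$, is
$w_{n,m}$ from~\eqref{wnm}, halved if $n=m$. Those of $c_*$ and $\xi_m$ are $\dot\phi$ and $-L^{-1}(f_2p_m)$, up to multiples of $\phi'$.
These multiples drop out below because $\phi'$ is odd. The function $\av{f'(u)}$ differs from $\omega_0$, to this order, by a time derivative, which has no part of type zero.
So the derivatives of $\omega_0$ are the $g_m$. Next take the $\psi_n$-coordinate of the coefficient of $c_*\zeta_n$, or of $\xi_m\zeta_n$, in~\eqref{lind}.
The corresponding derivative of $\tilde\Omega_n/n$ is
\[
 \av{(W_m-\delta_{mj})p_n}-\tfrac12\delta_{mn}\av{f_3p_n^2}+\Gamma_{mn},
\]
where $m=j$ stands for $c_*$. Thus the derivatives of $\omega_n/n$ are the $B_{mn}$, also for $n=j$.
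Returning to $\xi_j$ multiplies row $j$ of $(B,g)$ by $\mathsf c_j$ and adds bounded multiples of that row to the others.
Since $j\in\cT$, this only changes $\gamma$ in Proposition~\ref{twist}.
\end{proof}

\section{KAM iteration}\label{s:kam}

Set $a_n=0$ and $\xi_n=0$ for $n\notin S$ when $\xi\in\mathcal B$. Define
\[
 q_0=\eps^{1/24},\qquad q_{\nu+1}=q_\nu^{25/24},\qquad \lambda_\nu=q_\nu^{24},\qquad
 \rho^{(\nu)}=q_\nu^{50}=\lambda_{\nu+1}^2,\qquad \sigma_\nu=\tfrac\sigma2(1+2^{-\nu}).
\]
For each $n\in S$, bisect the $n$th side of $\mathcal B$ just until the pieces have length at most $\rho^{(\nu)}n^{-2\alpha}/100$.
Only finitely many sides are divided. The products of the pieces are the \emph{cells} of level $\nu$; we discard the null set of their common boundaries.
To such a cell we attach the norms with its center $\xi^*$ and with
\[
 \rho=\rho^{(\nu)},\qquad \lambda=\lambda_\nu,\qquad r_n=2\max(\eps a_n,\lambda_\nu n^{-\alpha})\quad(n\ne j).
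\]
The sites used as parameters at step $\nu$ are
\[
 \cT_\nu=\{n\in S:\eps a_n\ge\lambda_{\nu+1}n^{-\alpha}\}.
\]
These finite sets increase to $S$, and contain $S\cap[1,n_0]$ when $\eps$ is small. If $m\in\cT_\nu$, then $m^{249\alpha}\le q_\nu^{-25}$.
Hence the $m$th side of a cell of level $\nu$ has length at least
\begin{equation}\label{side}
 \rho^{(\nu)}m^{-2\alpha}/200\ge q_\nu^{50+1/4}/200 .
\end{equation}

\begin{proposition}[Induction]\label{kam}
For small $\eps$ there are nested families of \emph{good} cells, containing all cells of level zero, with the following properties.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The passage from level $\nu$ to level $\nu+1$ removes probability at most $q_\nu^{1/4}$.
\item Each good cell of level $\nu$ carries a real reversible field $N+P$, where $N$ is a rotation and $\|P\|_{\sigma_\nu}\le q_\nu^{84}$.
At level zero this is the field of Proposition~\ref{bnf}.
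\item On a good subcell of level $\nu+1$, the rotation is $N^+=N+P_0$, where $P_0$ is the block of type zero. The field is the pullback
of $N+P$ by the time-one map $\Phi_\nu$ of a generator $F$. In the norm of the subcell, $\|F\|\le q_\nu^{30}$ at a width exceeding $\sigma_{\nu+1}$ by $2^{-\nu}/C$.
\end{enumerate}
The frequencies $\omega^+$ of $N^+$ satisfy, on the cell of level $\nu$,
\begin{equation}\label{freq}
 |\partial_m\omega^+_n-T_{nm}|\le Cq_0^{34}e_{nm}\quad(n\ge1),\qquad |\partial_m\omega_0^+-T_{0m}|\le Cq_0^{34}.
\end{equation}
\end{proposition}

\begin{proof}
Apply Proposition~\ref{bnf} with $\lambda=10\eps$. Then $\|P\|\le Cq_0^{96}$, and restriction to a cell of level zero costs a factor $Cq_0^{-2}$.
This starts the induction. Fix a good cell of level $\nu$ and write $q=q_\nu$. For small $\eps$, any factor $C^{\nu+1}$ is absorbed by a small power of $q$.

\medskip\noindent\textit{1. The frequencies.} The rotation $N^+-N^0$ is the sum of $N^T$ and the blocks $P_0$ of levels $i\le\nu$.
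The latter have norms at most $q_i^{34}\rho^{(i)}$. The definition of $|\cdot|'$, or Cauchy's estimate if $m=j$, gives~\eqref{freq}.
Also $\sup_n|\omega^+_n-\omega^0_n|\le C\eps^2$. On a subcell write $N^+=N^*+\tilde N$, where $N^*$ has the constant frequencies
$\omega^*$ given by $\omega^+$ at the center. The Schwarz lemma, applied to each summand, gives
\begin{equation}\label{Ntilde}
 \|\tilde N\|_{\sigma_\nu}\le C\rho^{(\nu+1)}=Cq^{52+1/12}
\end{equation}
in the norm of the subcell. For $|\cdot|'$ the same gain comes from the factor $\rho$ in its definition.

\medskip\noindent\textit{2. Restriction.} On passing to a subcell, the $\rho_n$ are multiplied by $q^{25/12}$. The $r_n$ are multiplied by factors in $[q,1]$,
and by exactly $q$ if $n\notin\cT_\nu$. The norm of any block therefore grows by at most $q^{-25/12}$.

Let $P^{\rm h}$ be the sum of the blocks with $\sum_{n\notin\cT_\nu}|k_n|\ge6$. Their $z$-components contain at least five factors with index outside $\cT_\nu$,
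and so gain $q^5/q$. Their other components gain at least $q^{6-25/12}$. Thus $\|P^{\rm h}\|\le q^{90-25/12}$ on every subcell.

\medskip\noindent\textit{3. The resonant blocks.} Consider one of the remaining types $k\ne0$. Call it resonant on a subcell if $|k\cdot\omega^*|<q^{51}$.
If $k$ vanishes on $\cT_\nu$, then $k_j=0$, and by~\eqref{dio} it is never resonant. Otherwise, \eqref{freq} and~\eqref{esum} give
\[
 \Bigl|\partial_m(k\cdot\omega^+)-\sum_nk_nT_{nm}\Bigr|\le Cq_0^{34}\Bigl(\max_{n\in\cT_\nu}n|k_n|+5\Bigr)\qquad(m\in\cT_\nu).
\]
By Propositions~\ref{twist}(a) and~\ref{bnf}, there is $m\in\cT_\nu$ such that $|\partial_m(k\cdot\omega^+)|\ge\gamma/2$ on the whole cell.
Count the centers of the subcells along lines in the direction $m$. Their spacing is less than $q^{51}$. By~\eqref{side}, $k$ is resonant on a proportion at most
$Cq^{3/4}\le q^{1/2}$ of the subcells.

Let $P^{\rm r}$ be the sum of the resonant blocks, measured for the moment in the norm of the parent cell. The average of $\|P^{\rm r}\|^p$ over the subcells is at most $q^{1/2}\|P\|^p$.
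Declare a subcell good if $\|P^{\rm r}\|^p\le q^{1/4}\|P\|^p$. Markov's inequality gives (a). Since $p=1/24$, on a good subcell
$\|P^{\rm r}\|\le q^6\|P\|$. After restriction, $\|P^{\rm r}\|\le q^{90-25/12}$.

\medskip\noindent\textit{4. The homological equation.} We now use the norms of a good subcell. Let $P^{\rm n}=P-P_0-P^{\rm h}-P^{\rm r}$, so that
$\|P^{\rm n}\|\le q^{84-25/12}$. Let $\mathcal I$ divide each block by $ik\cdot\omega^*$. Since $\ad_{\tilde N}$ preserves types, we can define
\[
 F=\mathcal I\sum_{i=0}^5(-\ad_{\tilde N}\mathcal I)^iP^{\rm n},\qquad\text{so that}\qquad
 [N^+,F]=P^{\rm n}-(\ad_{\tilde N}\mathcal I)^6P^{\rm n}.
\]
Divide the loss $\sigma_\nu-\sigma_{\nu+1}$ into eight equal parts. By~\eqref{Ntilde} and Lemma~\ref{bracket}, each factor $\ad_{\tilde N}\mathcal I$ gains
$C2^\nu q^{13/12}\le q$. Hence $\|F\|\le Cq^{33-25/12}\le q^{30}$. The sets of types are symmetric under $k\mapsto-k$, so $F$ is real and invariant under the reversing involution.
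The new perturbation is
\[
 P^+=P^{\rm h}+P^{\rm r}+(\ad_{\tilde N}\mathcal I)^6P^{\rm n}
 +\sum_{i\ge1}\frac{\ad_F^i}{i!}\Bigl(P-P_0+\frac{[F,N^+]}{i+1}\Bigr).
\]
Each of the four terms has norm at most $q^{90-25/12}$. Since $90-\frac{25}{12}>\frac{175}2$, we obtain
$\|P^+\|_{\sigma_{\nu+1}}\le q^{175/2}=q_{\nu+1}^{84}$.
\end{proof}

\section{The limiting torus}\label{s:limit}

\subsection{Proof of the main theorem}
Let $\mathcal G_0$ be the set of points lying in a good cell of every level. It is Borel, and
$\mathbb P(\mathcal G_0)\ge1-\sum_\nu q_\nu^{1/4}\ge1-\eps^{1/100}$. Fix $\xi\in\mathcal G_0$. For $\theta\in\T^S$, let $x(\theta)$ be the point with actions $\xi$ and with
\[
 \theta_0=0,\qquad z_{\pm j}=e^{\pm i\theta_j},\qquad z_{\pm n}=\sqrt{\xi_n}\,e^{\pm i\theta_n}\quad(n\in S\setminus\{j\}),
\]
the other $z_n$ being zero. It belongs to the polydisc of every level. It depends continuously on $\theta$ in each norm $|\cdot|_\infty$, because $\sqrt{\xi_n}/r_n\to0$.

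\medskip\noindent\textit{Convergence and invariance.} The norms $|\cdot|_\infty$ and $|\cdot|_*$ increase with the level. By Lemma~\ref{bracket}, the derivatives of
$\Phi_0\circ\dots\circ\Phi_\nu$ are uniformly bounded from level $\nu+1$ to level zero. These compositions therefore converge uniformly on the points $x(\theta)$,
and move them by $O(q_0^{30})=O(\eps^{5/4})$ in the norm of level zero. Let $\Psi$ be the limit composed on the left with $\Phi^1\circ\Phi^2\circ\Phi^3$, and set
\[
 U_\xi(\theta)=\mathcal U(\Psi(x(\theta))).
\]
The coordinates $z_n$, $n\in\cZ$, of $\Psi(x(\theta))$ are $O(\eps|n|^{-\alpha})$, and $\Psi$ changes the angles $\theta_0,\vartheta$ by $O(\eps)$.
By Young's inequality, $h$ and $w$ are analytic near zero in each Sobolev space of order at least one. Hence $U_\xi$ is continuous into $H^{s+4}_0$,
and the first two assertions of (i) hold.

The frequencies of the successive rotations, evaluated at $\xi$, converge uniformly in $n$ to a limit $\omega(\xi)$. The limit is Borel, since it is also the limit of
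the values at the centers of the cells. An orbit of the rotation of level $\nu$ through $x(\theta)$ solves the equation of that level with error at most $q_\nu^{84}$.
Its image solves the equation for $N^0+P^0$ with error $O(q_\nu^{84})$. We pass to the limit in the integral equation for $\mathcal R^{-t}x(t)$.
This shows that $\Psi$ maps the rotation with frequencies $\omega(\xi)$ to exact solutions.

All our maps commute with shifts of $\theta_0$. They also commute with $z_n\mapsto e^{int}z_n$, because $\pi(k)=0$ on $\cK$.
So $\mathcal U\circ\Psi$ depends only on $\hat z$ and $\xi$. Therefore $U_\xi(\theta+t\varpi)$ solves~\eqref{pde}, where
\[
 \varpi_n=\omega_n+n\omega_0 .
\]
The regularity in (ii) follows from the decay of the $z_n$ and from $\omega_n=O(n^3)$. A continuous function of a linear flow on a compact torus is Bohr almost periodic. This proves (ii).

\medskip\noindent\textit{The metric estimate.} Put $\varrho=\|z_\xi(\theta)-z_\xi(\theta')\|_s$. Join $\theta$ to $\theta'$ along the shortest arcs.
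The velocity $v$ of the corresponding path $x(\cdot)$ has only $z$-components, and $\|v\|_s\le C\varrho$. Fix $\nu'$, and let $\mathcal E_\nu$ be the norm $|\cdot|_*$ of level $\nu+1$ of
$d(\Phi_\nu\circ\dots\circ\Phi_{\nu'})v-v$. Lemma~\ref{bracket} gives
\[
 \mathcal E_\nu\le\mathcal E_{\nu+1}+C2^\nu q_\nu^{30}\bigl(q_\nu^{-25}\varrho+\mathcal E_{\nu+1}\bigr).
\]
Thus $\mathcal E_0\le Cq_0^5\varrho$, uniformly in $\nu'$. In the norm with $\lambda=10\eps$, the maps $\Phi^3$ and $\Phi^2$ add $O(\eps\varrho)$ to the error. The map $\Phi^1$ adds $O(\varrho)$ but preserves $\hat z_j$.
A vector of size $\mathcal E$ in this norm has angular components $O(\mathcal E)$, and its components $(z_n)_{n\in\cZ}$ are $O(\eps\mathcal E)$ in $H^s$.

Integrate along the path and let $\nu'\to\infty$. The increment of $\theta_0$ is $O(\varrho)$. The increments of $\hat z_j$ and of $(z_n)_{n\in\cZ}$ are those of $x(\cdot)$, up to $o(\varrho)$ as $\eps\to0$.
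Passing from $z_n$ to $\hat z_n$ multiplies the latter by phases and adds $O(\eps\varrho)$ in $H^s$. By~\eqref{U},
\[
 U_\xi(\theta)-U_\xi(\theta')=\phi(\cdot+\beta)-\phi(\cdot+\beta')
 +\sum_{n\in\cZ}(\hat z_n-\hat z_n')e^{-in\beta}\psi_n(\cdot+\beta)+O(\eps\varrho)
\]
in $H^s$, where $e^{ij\beta}=\hat z_j$ and $e^{ij\beta'}=\hat z'_j$. If $\beta-\beta'$ is small modulo $2\pi/j$, the Riesz property of $\phi'$ and the $\psi_n$ shows that the norm is comparable to $\varrho$.
Otherwise the first difference dominates, because $\phi$ has minimal period $2\pi/j$. As $\mu\to0$, we have $\phi=2\sqrt\mu\cos jx+O(\mu^{3/2})$, and the map
$e^{inx}\mapsto\psi_n$ tends to the identity in operator norm. So the constant can be taken to tend to $1$. This proves (i).

\medskip\noindent\textit{Rational independence.} Let $k\ne0$ be finitely supported in $S$. By Propositions~\ref{twist}(b) and~\ref{bnf}, together with \eqref{freq} and~\eqref{esum}, there is $m\in S$ such that
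\[
 |\partial_m(k\cdot\omega^++\pi(k)\omega_0^+)|\ge\gamma/4
\]
on every good cell of every level. The smallness of $\eps$ needed here does not depend on $k$. On $\mathcal G_0$, the function being differentiated at level $\nu$ differs from $k\cdot\varpi$ by at most $C_kq_\nu^{84}$.
Within a cell, a level set of $k\cdot\varpi$ therefore meets each line in the direction $m$ in a set of diameter at most $C_kq_\nu^{84}$.
For large $\nu$ we have $m\in\cT_\nu$. By~\eqref{side} and Fubini's theorem, the level set has probability at most $C_kq_\nu^{33}$, and hence probability zero.
Removing the zero sets for all $k$ gives $\mathcal G$. Density of the orbits follows from Kronecker's theorem. This proves (iii) and Theorem~\ref{main}.\qed

\subsection{Proof of Corollary~\ref{cor}}
Take $a_n=n^{-250\alpha}$.

(a) The intervals $\mathcal M_j$, $j\in S$, cover $(0,\infty)$. So for almost every $\mu>0$ and all small $b>0$, the masses of the tori contain a measurable subset of
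$\mu+[b/2,b]$ of measure at least $b/4$. Let $E$ be a measurable hull of the set of masses that are not attained. No such $\mu$ is a density point of $E$. Hence $E$ is a null set.

(b) Fix $j\in S$. Choose $b_j$ so small that every $\mu\in I_j=[b_j/2,b_j]$ lies in $\mathcal M_j$, has $C\le e^{1/64}$, and has $\|\phi_{j,\mu}\|_{s+4}<\eps_0$.
Let $E_\eps$ be the set of $\mu\in I_j$ for which Theorem~\ref{main} applies for all $\eps'\le\eps$, with tori in the ball of radius $\eps_0$.
As $\eps\to0$, these sets increase to a set of full measure, so their outer measures tend to $|I_j|$.

Put $b=\eps^2a_j^2$. Working from left to right, choose finitely many disjoint intervals $\mu+[b/2,b]$, $\mu\in E_\eps$, which cover $E_\eps+b/2$ up to a set of arbitrarily small measure.
On each of them apply Theorem~\ref{main}, with $\mu+\xi_j$ as the $j$th coordinate and $b_n=\eps^2a_n^2$ for $n\ne j$.
For small $\eps$, the union of the resulting good sets has probability at least $1-\vartheta$ in $\prod_{n\in S}[b_n/2,b_n]$.\qed

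\begin{thebibliography}{99}
\bibitem{AM} M.~Aizenman and S.~Molchanov, \emph{Localization at large disorder and at extreme energies: an elementary derivation}, Comm. Math. Phys. \textbf{157} (1993).
\bibitem{BGR} J.~Bernier, B.~Gr\'ebert and T.~Robert, \emph{Infinite dimensional invariant tori for nonlinear Schr\"odinger equations}, arXiv:2412.11845.
\bibitem{BP} J.~Bernier and M.~Procesi, \emph{Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations}, arXiv:2610.26044.
\bibitem{BKM} M.~Berti, T.~Kappeler and R.~Montalto, \emph{Large KAM tori for quasi-linear perturbations of KdV}, arXiv:1908.08768.
\bibitem{Bo} J.~Bourgain, \emph{On invariant tori of full dimension for 1D periodic NLS}, J. Funct. Anal. \textbf{229} (2005).
\bibitem{CMS} C.~Carminati, S.~Marmi and D.~Sauzin, \emph{There is only one KAM curve}, arXiv:1104.2979.
\bibitem{CMT} G.~Ciampa, R.~Montalto and S.~Terracina, \emph{Large amplitude traveling waves for the non-resistive MHD system}, arXiv:2401.17943.
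\bibitem{Hu} G.~Huang, \emph{Infinite-dimensional invariant tori for generalized Benjamin--Ono equations on the circle}, arXiv:2612.03140.
\bibitem{Jo} M.~A.~Johnson, \emph{Nonlinear stability of periodic traveling wave solutions of the generalized Korteweg--de Vries equation}, arXiv:0901.4948.
\bibitem{KP} T.~Kappeler and J.~P\"oschel, \emph{KdV \& KAM}, Springer, 2003.
\bibitem{Ka} T.~Kato, \emph{Perturbation theory for linear operators}, 2nd ed., Springer, 1976.
\bibitem{Ko} P.~Koosis, \emph{Introduction to $H_p$ spaces}, 2nd ed., Cambridge University Press, 1998.
\bibitem{Ku} S.~B.~Kuksin, \emph{A KAM-theorem for equations of the Korteweg--de Vries type}, Rev. Math. Math. Phys. \textbf{10} (1998).
\bibitem{MS} S.~Marmi and D.~Sauzin, \emph{A quasianalyticity property for monogenic solutions of small divisor problems}, arXiv:0706.0138.
\bibitem{Po} J.~P\"oschel, \emph{On the construction of almost periodic solutions for a nonlinear Schr\"odinger equation}, Ergodic Theory Dynam. Systems \textbf{22} (2002).
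\bibitem{St} G.~Staffilani, \emph{On solutions for periodic generalized KdV equations}, Internat. Math. Res. Notices (1997).
\bibitem{TL} Z.~Tong and Y.~Li, \emph{What is the fate of full-dimensional tori with polynomial decay in nonlinear Schr\"odinger equations?}, arXiv:2610.22072.
\bibitem{WY} Y.~Wu and X.~Yuan, \emph{Infinite-dimensional invariant tori for the perturbed modified KdV equation}, arXiv:2611.24652.
\end{thebibliography}
\end{document}
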